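\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb}

\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}

\newcommand{\mC}{{\mathbb C}}
\newcommand{\mG}{{\mathbb G}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mZ}{{\mathbb Z}}

\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pt}{\operatorname{pt}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vir}{\operatorname{vir}}

\title{One--cycles and the Picard number of Fano $T$--varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex Fano variety of dimension $n$ on which a
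torus acts with finitely many fixed points. We show that the invariant
curves of anticanonical degree one through a suitable fixed point span
a subspace of codimension at most $n$ in the space of numerical classes
of one--cycles. Hence the Picard number is at most $2n$ if no three
tangent weights at a fixed point are proportional; this bound was known
for toric and spherical varieties. When $X$ has only finitely many
invariant curves, the bound is attained only by the powers of the del
Pezzo surface of degree $6$. We also prove that $b_2\le 2n$ for every
monotone Hamiltonian GKM space of real dimension $2n$.
\end{abstract}

\maketitle

\section*{Introduction}

The curves on a smooth complex Fano variety $X$ generate a polyhedral
cone in the space $N_1(X)_{\mR}$ of one--cycles modulo numerical
equivalence. The dimension $\rho$ of this space, the {\it Picard
number}, is bounded in terms of $n=\dim X$ \cite{KMM92}, but the true
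size of the bound is unknown. The maximal values for $n=2,3,4$ are
$9,10,18$ (see \cite{Ca24}). Products of del Pezzo surfaces suggest that
$\rho\le 9n/2$ (see \cite{De03}); to our knowledge, no linear bound has
been proved in general.

\smallskip

The difficulty comes from the {\it lines}, by which we mean the rational
curves of anticanonical degree one. Indeed, the generalized Mukai
conjecture \cite{BCDD03} asserts that $\rho(\iota-1)\le n$, where $\iota$
is the least anticanonical degree of a rational curve; a proof is given
in the recent preprint \cite{OA26}. This yields $\rho\le n$ if $X$
contains no line, and nothing otherwise.

\smallskip

More is known in the presence of a large group action. Casagrande
\cite{Ca06} proved Batyrev's conjecture that $\rho\le 2n$ for toric $X$.
This was extended to horospherical varieties by Pasquier \cite{Pa08}, to
spherical varieties by Gagliardi and Hofscheier \cite{GH15}, and to all
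Gorenstein toric Fano varieties by He and Nill \cite{HN26}. Each of
these proofs rests on a classification by polytopes. In another
direction, Brion \cite{Br03} showed that if a semisimple group acts with
a unique closed orbit, then $N_1(X)$ has a basis of rational curves
through a common point. He also noted that the duality behind this
result fails for most torus actions, already for toric surfaces.

\smallskip

Here we obtain a substitute for Brion's basis whenever a torus acts on
$X$ with finitely many fixed points. There is a fixed point $x$, and
there are connected invariant effective one--cycles $C_1,\ldots,C_\rho$
through $x$, whose classes form a basis of $N_1(X)_{\mQ}$ and satisfy
$$
\sum_{i=1}^{\rho}(-K_X\cdot C_i-1)\le n.
$$
So at least $\rho-n$ of them are lines through $x$. It follows that
$\rho\le 2n$ if no three tangent weights at a fixed point are
proportional (Theorem \ref{basis}). This condition holds for all smooth
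spherical varieties. It also holds for the {\it GKM varieties}, those
with finitely many fixed points and invariant curves, where the orbits
may have arbitrarily large codimension. For GKM varieties we show that
$\rho=2n$ only if $X$ is a power of the del Pezzo surface of degree $6$
(Theorem \ref{equality}).

\smallskip

The proof of the inequality for GKM varieties does not need a complex
structure. It yields the sharp bound $b_2\le 2n$ for monotone
Hamiltonian GKM spaces of real dimension $2n$ (Theorem
\ref{symplectic}). In real dimension $6$, these spaces are diffeomorphic
to Fano threefolds \cite{CK23}. In real dimension $8$, the existence of a
bound for $b_2$ is raised as a question in \cite{GLS24}; see \cite{KSZ26}
for related finiteness problems.

\smallskip

We work with the eigenvalues of equivariant quantum multiplication by
divisors. As in \cite{Gi98}, they are indexed by the fixed points, and
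those at $x$ only involve connected cycles through $x$. We show that
their Jacobians, multiplied by the quantum Euler class, are the values
of a single class of degree $n+\rho$ with polynomial coefficients. The
idea of detecting independent curve classes by differentiating
eigenvalues comes from \cite{OA26}, and so does the argument of Lemmas
\ref{descendant} and \ref{product}. That work assumes $\iota\ge2$, so we
give full proofs.

\smallskip

The general problem stays open, even for torus actions with finitely
many fixed points. For these, Theorem \ref{basis} reduces it to bounding
the rank of the invariant lines through one point; we do this only under
the above condition on the weights.

\section{The quantum multiplication by divisors}

We first set up notation. Cohomology has rational coefficients, and is
graded by half of the usual degree.

Let $X$ be a smooth complex Fano variety of dimension $n\ge1$, with an
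action of a torus $T$ such that $X^T$ is finite. Then $X$ is paved by
affine spaces \cite{Bi73}, so that it has no odd cohomology, and
$N=H_2(X,\mZ)=N_1(X)$ is free of rank $\rho$. The invariant curves are
rational, and every curve is rationally equivalent to an effective
invariant cycle \cite{Hi84}.

The {\it degree} of $\beta\in N$ is $d(\beta)=-K_X\cdot\beta$. The monoid
$M$ of effective classes generates $N$, and has finitely many elements
of each degree. For $x,y\in X^T$, let $M_{x,y}$ be the set of classes of
non--zero effective invariant one--cycles whose support is connected and
contains $x$ and $y$. Then $M_x=M_{x,x}\cup\{0\}$ is a monoid, and
$M_x+M_{x,y}\subseteq M_{x,y}\subseteq M_x$. Put
$$
m(x)=\inf\{d(\beta_1)+\cdots+d(\beta_\rho)~\vert~
\beta_1,\ldots,\beta_\rho\in M_x\text{ form a basis of }N_{\mQ}\}.
$$

Let $S=H^*_T(\pt)=\mQ[t_1,\ldots,t_r]$, with fraction field $K$. The
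$S$--module $H=H^*_T(X)$ is free, and its Poincar\'e pairing $(a,b)$ is
perfect. A class $a\in H$ is determined by its restrictions $a(x)\in S$
to the fixed points. We denote by $\delta_x\in H$ the class of
$x\in X^T$, and by $e_x=\delta_x(x)$ the product of the tangent weights
at $x$; then $a=\sum_x a(x)\,\delta_x/e_x$. If $C$ is a smooth invariant
curve with fixed points $x,y$ and tangent weight $w$ at $x$, then
\begin{equation}\label{edge}
D(x)-D(y)=(D\cdot C)\,w\qquad\text{for all }D\in H^2_T(X).
\end{equation}

Next we recall some facts on equivariant quantum cohomology (see
\cite{Gi96}, \cite{GP99}, \cite{CK99}). Let $R=S[N]$ be the ring of
Laurent polynomials with monomials $q^\beta$, graded by
$\deg t_i=1$ and $\deg q^\beta=d(\beta)$. The equivariant
Gromov--Witten invariants of genus zero lie in $S$. The formula
$$
(a*b,c)=(ab,c)+\sum_{\beta\ne0}\langle a,b,c\rangle_\beta\,q^\beta
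$$
makes $A=H\otimes_SR$ a commutative, associative, graded $R$--algebra;
the sum is finite for degree reasons. For $D\in H^2_T(X)$, the divisor
axiom reads
\begin{equation}\label{divisor}
D*a=Da+\sum_{\beta\ne0}(D\cdot\beta)\,q^\beta L_\beta a,
\qquad\text{where }(L_\beta a,b)=\langle a,b\rangle_\beta.
\end{equation}
By virtual localization, an invariant of class $\beta\ne0$ having
$\delta_x$ and $\delta_y$ among its insertions vanishes unless
$\beta\in M_{x,y}$.

Let $\Lambda$ be the ring of formal series
$f=\sum_{\beta\in M}f_\beta q^\beta$ with coefficients in $K$. The
{\it exponents} of $f$ are those $\beta$ such that $f_\beta\ne0$, and
$\nu(f)$ denotes their least degree. Then $\Lambda$ is a local domain,
complete for the valuation $\nu$. We say that $f$ is {\it homogeneous of
degree $k$} if every $f_\beta$ is homogeneous of degree $k-d(\beta)$. The
fraction field $\Omega$ of $\Lambda$ contains the fraction field $\cF$
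of $R$. Every $D\in H^2_T(X)$ defines a $K$--linear derivation
$\partial_D$ of these rings, by
$\partial_D(q^\beta)=(D\cdot\beta)q^\beta$.

The idempotents $\delta_x/e_x$ of $H\otimes_SK$ lift uniquely to
idempotents $\varepsilon_x$ of $(H\otimes_S\Lambda,*)$. So we obtain
homomorphisms of $R$--algebras
$$
\lambda_x:A\rightarrow\Omega,\qquad
a*\varepsilon_x=\lambda_x(a)\,\varepsilon_x\qquad(x\in X^T),
$$
which identify $A\otimes_R\Omega$ with a product of copies of $\Omega$.
If $a\in H$, then $\lambda_x(a)$ lies in $\Lambda$ and has constant term
$a(x)$.

\begin{lemma}\label{expansion}
Let $x\in X^T$.
\begin{enumerate}
\item
If $a\in H$ is homogeneous, then $\lambda_x(a)$ is homogeneous of the
same degree, with exponents in $M_x$. For $y\ne x$, the exponents of
$\lambda_x(\delta_y)$ lie in $M_{x,y}$.
\item
There exist $c_{x,\beta}\in K$ such that, for all $D\in H^2_T(X)$,
$$
\lambda_x(D)=D(x)+\sum_{\beta\in M_{x,x}}
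c_{x,\beta}\,(D\cdot\beta)\,q^\beta.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $p_y=\lambda_x(\delta_y/e_y)$, and let $p'_y$ be $p_y$ minus its
constant term. Applying $\lambda_x$ to $\delta_x*\delta_y$ gives
$$
p'_y=-p'_x\,p'_y+\sum_{\beta\in M_{x,y}}\ \sum_{z\in X^T}
\frac{\langle\delta_x,\delta_y,\delta_z\rangle_\beta}{e_xe_y}
\,q^\beta\,p_z.
$$
Here the fraction is homogeneous of degree $-d(\beta)$. By induction on
the degree of the exponents, every $p'_y$ is homogeneous of degree $0$,
with exponents in $M_{x,y}$. Now use $\lambda_x(a)=\sum_ya(y)p_y$.

(2) Apply $\partial_{D'}$ to the equation
$D*\varepsilon_x=\lambda_x(D)\varepsilon_x$, and pair the result with
$\varepsilon_x$. Since $D*$ is self--adjoint, \eqref{divisor} yields
$$
\partial_{D'}\lambda_x(D)\;(\varepsilon_x,\varepsilon_x)=
\sum_{\beta\ne0}(D\cdot\beta)(D'\cdot\beta)\,q^\beta\,
(L_\beta\varepsilon_x,\varepsilon_x).
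$$
As $(\varepsilon_x,\varepsilon_x)$ has constant term $1/e_x$, it follows
that $\partial_{D'}\lambda_x(D)=\partial_D\lambda_x(D')$. Take for $D'$
the anticanonical class, and compare the coefficients of $q^\beta$.
\end{proof}

Fix a basis of $N$, with corresponding variables $q_1,\ldots,q_\rho$, and
lift the dual basis to $D_1,\ldots,D_\rho\in H^2_T(X)$. Put
$\partial_i=\partial_{D_i}=q_i\,\partial/\partial q_i$, and consider the
Jacobian
$$
J_x=\det\big(\partial_i\lambda_x(D_j)\big)_{1\le i,j\le\rho}\in\Lambda.
$$
It is homogeneous of degree $\rho$.

\begin{lemma}\label{jacobian}
We have $\nu(J_x)\ge m(x)$. If $J_x=0$, then $\lambda_x(D)=0$ for some
$D\in H^2_T(X)$ with non--zero image in $H^2(X)$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{\beta\in M_{x,x}~\vert~c_{x,\beta}\ne0\}$. By Lemma
\ref{expansion} and the Cauchy--Binet formula,
$$
J_x=\sum_{\{\beta_1,\ldots,\beta_\rho\}\subseteq\Sigma}
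\det(\beta_1,\ldots,\beta_\rho)^2\,
c_{x,\beta_1}\cdots c_{x,\beta_\rho}\,q^{\beta_1+\cdots+\beta_\rho}.
$$
This proves the inequality.

Assume that $\Sigma$ spans $N_{\mQ}$. Let $\ell:N\rightarrow\mR$ be an
injective linear form, so close to $d$ that every set
$\{\beta\in M~\vert~\ell(\beta)\le c\}$ is finite. Define $\beta_i$
inductively as the element of $\Sigma$ which minimizes $\ell$ outside
the span of $\beta_1,\ldots,\beta_{i-1}$. Any basis
$\beta'_1,\ldots,\beta'_\rho$ contained in $\Sigma$ and ordered by $\ell$
satisfies $\ell(\beta'_i)\ge\ell(\beta_i)$ for all $i$. Thus, the
exponent $\beta_1+\cdots+\beta_\rho$ arises from a unique basis, and
$J_x\ne0$.

So if $J_x=0$, some non--zero class in $H^2(X)$ vanishes on $\Sigma$. Its
lift $D$ such that $D(x)=0$ satisfies $\lambda_x(D)=0$.
\end{proof}

The coefficients of $J_x$ are rational functions of $t_1,\ldots,t_r$. We
clear their denominators with the {\it quantum Euler class} \cite{Ab00}
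$$
\Delta=\sum_i a_i*a^i\in A,
$$
where $(a_i)$, $(a^i)$ are dual homogeneous bases of $H$. It satisfies
$\Tr_{A/R}(a)=(\Delta,a)$ for all $a\in A$. The series
$\lambda_x(\Delta)\in\Lambda$ is homogeneous of degree $n$, with constant
term $e_x$.

\begin{lemma}\label{integral}
There exists $W\in A$ such that $\lambda_x(W)=\lambda_x(\Delta)\,J_x$ for
all $x\in X^T$.
\end{lemma}

\begin{proof}
The algebra $A_{\cF}=A\otimes_R\cF$ splits over $\Omega$, and hence is a
product of finite field extensions of $\cF$. The derivations
$\partial_i$ of $\cF$ extend uniquely to derivations of this algebra, and
these commute with every $\lambda_x$. Using these extensions, put
$J=\det(\partial_iD_j)\in A_{\cF}$. Then $\lambda_x(J)=J_x$, and we must
show that $W=\Delta*J$ lies in $A$. Since $(W,a)=\Tr(J*a)$ and the
pairing on $A$ is perfect, it suffices to show that $\Tr(J*a)\in R$ for
all $a\in A$.

We check this in each field factor $E$ of $A_{\cF}$. The image of $A$ lies
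in the integral closure $R'$ of $R$ in $E$. Consider a prime divisor of
$\operatorname{Spec}R'$, with ramification index $e$ over
$\operatorname{Spec}R$. The form
$$
\omega=dt_1\wedge\cdots\wedge dt_r\wedge
\frac{dq_1}{q_1}\wedge\cdots\wedge\frac{dq_\rho}{q_\rho}
$$
vanishes to order exactly $e-1$ along that divisor, whereas
$$
J\,\omega=dt_1\wedge\cdots\wedge dt_r\wedge
dD_1\wedge\cdots\wedge dD_\rho
$$
is regular there. So $J$ has a pole of order at most $e-1$. As the
residue fields have characteristic zero, this means that $J$ lies in the
inverse different at every prime of height one of $R$. Since $R$ is
normal, $\Tr_{E/\cF}(JR')\subseteq R$.
\end{proof}

\begin{proposition}\label{degree}
Assume that the $J_x$ are not all zero. Then:
\begin{enumerate}
\item
$m(x)\le n+\rho$ for some $x\in X^T$.
\item
If $m(x)\ge n+\rho$ for all $x\in X^T$, then equality holds for all $x$.
\end{enumerate}
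\end{proposition}

\begin{proof}
The class $W$ of Lemma \ref{integral} is non--zero. Write
$W=\sum q^\beta W_\beta$ with $W_\beta\in H$, and let $k$ be the least
degree of a class $\beta$ such that $W_\beta\ne0$. Fix such a class
$\beta$ of degree $k$. Then $W_\beta(x)\in S$ is the coefficient of
$q^\beta$ in $\lambda_x(\Delta)J_x$, and hence is homogeneous of degree
$n+\rho-k$. Therefore,
$$
W_\beta(x)\ne0\quad\Longrightarrow\quad m(x)\le\nu(J_x)\le k\le n+\rho.
$$
This proves (1). Under the assumption of (2), we obtain $k=n+\rho$. Then
$W_\beta$ has degree $0$, so that it is a non--zero constant, and the
above inequalities hold at every fixed point.
\end{proof}

\section{The one--cycles through a fixed point}

We now verify the assumption of Proposition \ref{degree}. The next two
lemmas deal with ordinary Gromov--Witten invariants, obtained by setting
$t_1=\cdots=t_r=0$. They follow \cite{OA26}, except that the dimension
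count in the first one has to allow for lines. A class $\beta\ne0$ is
called {\it free} if it is represented by a map $f:\mP^1\rightarrow X$
such that $f^*T_X$ is globally generated; then $d(\beta)\ge2$. Fix an
embedding $X\subseteq\mP^s$ by a multiple $-aK_X$.

\begin{lemma}\label{descendant}
If $\beta$ is free of degree $d$, then
$\langle\pt\,\psi^{d-2}\rangle_\beta\ge(ad)^{-d}$.
\end{lemma}

\begin{proof}
Choose a very general point $p\in X$. Then all rational curves through
$p$ are free \cite[II.3.11]{Ko96}, and some free map of class $\beta$
passes through $p$. In particular, $p$ lies outside the union of all
lines, which is closed.

Consider the graph space
$\cG=\overline{M}_{0,0}(X\times\mP^1,(\beta,1))$, of virtual dimension
$n+d$. A point of $\cG$ consists of a map $f:\mP^1\rightarrow X$ of
degree $d_0\ge0$, and of trees of positive degrees $d_1,\ldots,d_k$
attached at distinct points $z_1,\ldots,z_k$, where $\sum_{i\ge 0} d_i=d$.
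Multiplying the coordinates of $f$ by $\prod(z-z_i)^{ad_i}$ defines a
morphism $\varphi$ from $\cG$ to the projective space of $(s+1)$--tuples
of polynomials of degree at most $ad$ (see \cite{Gi96} and
\cite[Lemma 2.6]{LLY97}). It is equivariant for the action of $\mG_m$ on
the coordinate $z$.

Let $V$ be the affine space of those tuples whose coefficient of $z^{ad}$
is a fixed representative of $p$. This is a $\mG_m$--module with weights
among $\hbar,2\hbar,\ldots,ad\hbar$, where $\hbar$ is the weight of
$T_0\mP^1$. Its preimage $Z\subseteq\cG$ is the fiber at $p$ of the map
$f\mapsto f(\infty)$, defined on the open subset where no tree is
attached at $\infty$. So $Z$ is proper over $V$, and carries an
equivariant virtual class of dimension $d$. The fixed locus in $Z$ is the
fiber at $p$ of $\overline{M}_{0,1}(X,\beta)$, and its virtual normal
bundle has Euler class $\hbar(\hbar-\psi)$. By virtual localization,
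\begin{equation}\label{multiplicity}
\varphi_*[Z]^{\vir}=
\hbar^{-d}\,\langle\pt\,\psi^{d-2}\rangle_\beta\,[0]
\end{equation}
in the localized equivariant Chow group of $V$.

The open subset $Z^0\subseteq Z$ where $k=0$ is non--empty, unobstructed
of dimension $d$, and $\varphi$ is injective on it. We claim that
$\varphi(Z\setminus Z^0)$ has dimension less than $d$. Indeed, $f$ is
free or constant, and hence depends on $d_0$ parameters. If $d_i=1$, then
$f(z_i)$ lies on a line while $f(\infty)$ does not, which leaves finitely
many choices for $z_i$. So for $k\ge1$, the image of each stratum has
dimension at most
$$
d_0+\#\{i\ge1~\vert~d_i\ge2\}<d.
$$

By the claim, $\varphi_*[Z]^{\vir}$ is the class of the closure of
$\varphi(Z^0)$. Under a maximal torus of $\operatorname{GL}(V)$
containing $\mG_m$, this closure degenerates to a non--empty sum of
coordinate subspaces of dimension $d$. Each of them has class
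$c\,\hbar^{-d}[0]$ with $c\ge(ad)^{-d}$. Compare with
\eqref{multiplicity}.
\end{proof}

\begin{lemma}\label{product}
If $E_1,\ldots,E_k\in H^2(X)$ are non--zero, then
$E_1*\cdots*E_k\ne0$ in ordinary quantum cohomology.
\end{lemma}

\begin{proof}
Free classes are stable under addition. They span $N_{\mQ}$, since $X$ is
rationally connected, and a rational curve with suitable very free curves
attached deforms to a free curve (see \cite[II.7]{Ko96} and
\cite[Proposition 2.4]{TZ14}). So there is a free class $\eta$ such that
$E_i\cdot\eta\ne0$ for all $i$.

Define $v=\sum_{\beta\in M}v_\beta q^\beta$, where $v_\beta\in H^*(X)$, by
$v_0=\pt$ and
$(v_\beta,b)=\sum_j\langle\pt\,\psi^j,b\rangle_\beta$ for $\beta\ne0$.
Then $v$ satisfies the quantum differential equation $\partial_Dv=D*v$
for all $D\in H^2(X)$ \cite[\S10.2]{CK99}. Let $v_{\beta,m}$ be the
component of $v_\beta$ of degree $m-d(\beta)$. If $\beta\ne0$ and
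$v_{\beta,m}\ne0$, then $d(\beta)\ge\max(1,m-n)\ge m/(n+1)$. Choose a
norm on $H^*(X,\mR)$ such that $\|\pt\|=1$, and put
$u(\beta,m)=m!\,\|v_{\beta,m}\|$, with $u=0$ if $m<0$ or $\beta\notin M$.
Below, $c_1,c_2$ denote constants larger than $1$, and $\gamma$ runs over
a fixed finite subset of $M$.

The operator $D*$ is homogeneous of degree one. Taking $D=-K_X$, we
obtain $u(\beta,m)\le c_1\max_\gamma u(\beta-\gamma,m-1)$ for
$\beta\ne0$. So, after increasing $c_1$,
\begin{equation}\label{upper}
u(\beta,m)\le c_1^{m+1}\qquad\text{for all }\beta,\ m.
\end{equation}

Assume now that $E_1*\cdots*E_k=0$. By the Leibniz rule,
$\partial_{E_1}\cdots\partial_{E_k}v=Bv$, where $B$ is a sum of products
of at most $k-1$ operators, each being some $E_i*$ or one of its iterated
derivatives. The left--hand side multiplies $v_\beta$ by
$\prod(E_i\cdot\beta)$. In a small open cone around $\eta$, the absolute
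value of this product is at least a positive constant times
$d(\beta)^k$. For $\beta$ in that cone, it follows that
$$
u(\beta,m)\le\frac{c_2}{m}\,
\max_{\gamma,\ 1\le j<k}u(\beta-\gamma,m-j),
$$
the right--hand side being $0$ if $k=1$. Let $\beta$ be a large multiple
of $\eta$, of degree $d$. For some $\epsilon>0$ independent of $d$, we
may apply this inequality $\lfloor\epsilon d\rfloor$ times, starting from
$(\beta,d+n)$, without leaving the cone or the range $m\ge d/2$. Together
with \eqref{upper}, this yields
$$
u(\beta,d+n)\le(2c_2/d)^{\lfloor\epsilon d\rfloor}\,c_1^{d+n+1}.
$$
But $(v_\beta,1)=\langle\pt\,\psi^{d-2}\rangle_\beta$ by the string
equation. So Lemma \ref{descendant} gives
$u(\beta,d+n)\ge d!\,(ad)^{-d}\ge(3a)^{-d}$, a contradiction for large
$d$.
\end{proof}

Our first theorem follows readily.

\begin{theorem}\label{basis}
Let $X$ be a smooth complex Fano variety of dimension $n$ and Picard
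number $\rho$, on which a torus acts with finitely many fixed points.
\begin{enumerate}
\item
There exist a fixed point $x$ and effective invariant one--cycles
$C_1,\ldots,C_\rho$, each with connected support containing $x$, such
that their classes form a basis of $N_1(X)_{\mQ}$ and
$$
\sum_{i=1}^\rho(-K_X\cdot C_i-1)\le n.
$$
\item
The invariant lines through $x$ span a subspace of codimension at most
$n$ in $N_1(X)_{\mQ}$.
\item
If no three tangent weights at a fixed point (counted with multiplicity)
are proportional, then $\rho\le2n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition \ref{degree}, it suffices to show that some $J_x$ is
non--zero. Otherwise, Lemma \ref{jacobian} yields for every $x\in X^T$ a
class $E_x\in H^2_T(X)$, non--zero in $H^2(X)$, such that
$\lambda_x(E_x)=0$. The quantum product of all $E_x$ is killed by every
$\lambda_x$, and hence is zero. Setting $t_1=\cdots=t_r=0$ contradicts
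Lemma \ref{product}.

(2) At least $\rho-n$ of the $C_i$ have degree one, and hence are lines.

(3) An invariant curve through $x$ is fixed pointwise by a subtorus $T'$
of codimension one, and so lies in the component $Y$ of $X^{T'}$ through
$x$. The variety $Y$ is smooth, and $T_xY$ is the sum of the weight
spaces of $T_xX$ where $T'$ acts trivially. Thus $\dim Y\le2$, and the
dimensions of the various $Y$ add up to $n$. By (2), it suffices to show
that the lines in $Y$ through $x$ have at most $\dim Y$ distinct classes.

This is clear if $Y$ is a curve. Otherwise, $Y$ is a rational surface
where $T/T'\cong\mG_m$ acts with finitely many fixed points. It arises
from $\mP^2$ or a Hirzebruch surface by blowing up fixed points, the fixed
set being finite at each step. On the initial surface, the action extends
to a faithful action of a torus of dimension two. This torus fixes every
$T$--fixed point, and hence lifts at each step. So $Y$ is a toric surface
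having $x$ as a fixed point. Any line in $Y$ through $x$ degenerates to a
sum of boundary curves which contains $x$ and has degree one, that is, to
one of the two boundary curves through $x$.
\end{proof}

\medskip

\noindent
{\bf Remark 1.} The assumption of (3) holds for a maximal torus acting on
a smooth spherical variety \cite[\S7.1]{Br97}, so that we recover the
smooth case of the inequalities of \cite{Ca06}, \cite{Pa08},
\cite{GH15}. For an example with a small torus, let $g$ be a diagonal
matrix of size $k\ge3$ with distinct eigenvalues. The complete flags in
$\mC^k$ such that $gV_1\subseteq V_{k-1}$ form a smooth Fano variety of
dimension $k(k-1)/2-1$, which is GKM for a torus of dimension $k-1$. For
$k=3$, this is the del Pezzo surface of degree $6$.

The finiteness of $X^T$ cannot be dropped. The product of $\mP^1$ with a
del Pezzo surface of degree $4$ has $n=3$ and $\rho=7$, and at most two
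lines pass through any of its points.

\medskip

For GKM varieties, a localization argument can replace Lemmas
\ref{descendant} and \ref{product}. Recall that $X$ is GKM if and only if
the tangent weights at each fixed point are pairwise linearly
independent. The invariant curves are then smooth, and we call them
{\it edges}. They form a connected graph with vertex set $X^T$. There are
$n$ edges through each fixed point, one for each tangent weight; by
\eqref{edge}, two fixed points are joined by at most one edge. The next
proof uses a class of minimal degree to isolate a single term of the
localization formula, a device also used in \cite{Ho26}.

\begin{lemma}\label{field}
If $X$ is GKM, then $A_{\cF}$ is a field, and every $J_x$ is non--zero.
\end{lemma}

\begin{proof}
Let $E$ be a field factor of $A_{\cF}$, and let $\Phi$ be the set of those
$z\in X^T$ such that $\lambda_z$ factors through $E$. For $a\in A$, the
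sum $\sum_{z\in\Phi}\lambda_z(a)$ is the trace of an element of $E$
integral over $R$, and hence lies in $R$.

Assume that $\Phi\ne X^T$. Among the edges which join $\Phi$ to its
complement, choose one of least degree. Denote it by $C$, its class by
$\beta$, its fixed points by $x\in\Phi$ and $y\notin\Phi$, and its tangent
weight at $x$ by $w$. A connected effective invariant cycle which
contains $y$ and meets $\Phi$ has degree at least $d(\beta)$, with
equality only if it is a single edge. By Lemma \ref{expansion},
$\nu(\lambda_z(\delta_y))\ge d(\beta)$ for all $z\in\Phi$.

Let $D$ be the anticanonical class. Applying $\lambda_x$ to
\eqref{divisor} gives
$$
(\lambda_x(D)-D(y))\,\lambda_x(\delta_y)=
\sum_{\gamma\ne0}\ \sum_{z\in X^T}d(\gamma)\,q^\gamma\,
\langle\delta_y,\delta_z\rangle_\gamma\,\lambda_x(\delta_z/e_z).
$$
No class in $M_{y,z}+M_{x,z}$ has degree $d(\beta)$, by minimality.
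So only $z=x$ and $\gamma=\beta$ contribute to the coefficient of
$q^\beta$. By \eqref{edge}, the coefficient of $q^\beta$ in
$\lambda_x(\delta_y)$ is thus
$\langle\delta_x,\delta_y\rangle_\beta/w$. The class $[C]\in H$
restricts to $e_x/w$ at $x$, and to $0$ at the other points of $\Phi$.
Taking $a=[C]*\delta_y$, we conclude that
\begin{equation}\label{pole}
\frac{e_x}{w}\cdot\frac{\langle\delta_x,\delta_y\rangle_\beta}{w}\in S.
\end{equation}

The only invariant stable map of class $\beta$ with its two marked points
at $x$ and $y$ is the inclusion of $C$. Writing $N_C$ for the normal
bundle and $e$ for the product of weights, we obtain
$$
\langle\delta_x,\delta_y\rangle_\beta=
\frac{e_xe_y}{-w^2}\cdot\frac{e(H^1(C,N_C))}{e(H^0(C,N_C))}.
$$
The weights of $H^i(C,N_C)$ are congruent modulo $w$ to the other tangent
weights at $x$, so that none of them is proportional to $w$. Moreover,
$w$ divides each of $e_x$, $e_y$ exactly once. Hence the left--hand side
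of \eqref{pole} has a pole along $w=0$, a contradiction.

So $A_{\cF}$ is a field, and every $\lambda_x$ is injective. Now apply
Lemma \ref{jacobian}.
\end{proof}

A {\it Hamiltonian GKM space} is a compact connected symplectic manifold
with a Hamiltonian action of a compact torus, such that the fixed set is
finite and the tangent weights at each fixed point are pairwise linearly
independent. Its edges are the invariant $2$--spheres. It is
{\it positive} if $c_1$ is positive on every edge. This holds if it is
{\it monotone}, that is, if $c_1$ is a positive multiple of the
symplectic class.

\begin{theorem}\label{symplectic}
Every positive Hamiltonian GKM space $X$ of real dimension $2n$ satisfies
$b_2(X)\le2n$.
\end{theorem}

\begin{proof}
The facts on $H$ recalled in Section 1 hold for $X$, and the graph of
edges is connected. The equivariant Gromov--Witten invariants are
defined, lie in $S$, and satisfy associativity, the divisor axiom, and
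the same localization formula as in the algebraic case
\cite{Hi23} (see also \cite{HM25}).

Let $M$ and $N$ be the submonoid and the subgroup of $H_2(X,\mQ)$
generated by the edges, and put $d(\beta)=c_1\cdot\beta$. By
\eqref{edge}, a class in $H^2(X)$ which vanishes on all edges is zero; so
$N$ has rank $\rho=b_2(X)$. By positivity, $M$ has finitely many elements
of each degree, and only $0$ has degree zero. Section 1 and Lemma
\ref{field} use nothing else. Thus, $m(x)\le n+\rho$ for some fixed point
$x$. But $M_x$ contains at most $n$ classes of degree one, whence
$m(x)\ge2\rho-n$.
\end{proof}

\section{The GKM varieties of Picard number $2n$}

We finally determine the case of equality. Throughout this section, $X$ is
a GKM Fano variety such that $\rho=2n$; in particular, $n\ge2$.

For every fixed point $x$, we have $m(x)\ge2\rho-n=n+\rho$. By Lemma
\ref{field} and Proposition \ref{degree}, equality holds. So $M_x$
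contains a basis of $N_{\mQ}$ made of $n$ classes of degree one and $n$
classes of degree two. This has two consequences:

\begin{enumerate}
\item[(a)]
All edges are lines. The set $B(x)$ of classes of edges through $x$
consists of $n$ linearly independent elements.
\item[(b)]
$N_{\mQ}$ is spanned by $B(x)$ and the sets $B(y)$, where $y$ runs over
the neighbors of $x$.
\end{enumerate}

For $\beta\in B(x)$, we denote by $C_{x,\beta}$ the corresponding edge,
by $w_{x,\beta}$ its tangent weight at $x$, and by $x^\beta$ its other
fixed point. Let $E_\beta$ be the union of all lines of class $\beta$.
It is the image of the evaluation map $\ev:\cU\rightarrow X$, where
$\cU$ is the universal curve over $\cM=\overline{M}_{0,0}(X,\beta)$.
Since $d(\beta)=1$, the space $\cM$ is a projective scheme, and $\cU$ is
a $\mP^1$--bundle over it.

\begin{lemma}\label{exit}
\begin{enumerate}
\item
The map $\ev$ is finite, and $E_\beta$ is an invariant divisor. It
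contains a fixed point $x$ if and only if $\beta\in B(x)$.
\item
If $\beta\in B(x)$, then exactly one edge through $x$ is not contained
in $E_\beta$. Its class $\sigma_x(\beta)$ is the unique $\gamma\in B(x)$
such that $\beta\notin B(x^\gamma)$. Moreover, $[E_\beta](x)$ is a
positive multiple of $w_{x,\sigma_x(\beta)}$.
\item
If $y$ is a neighbor of $x$, then any element of $B(y)$ in the span of
$B(x)$ lies in $B(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (a), the fiber of $\ev$ at a fixed point $x$ contains one fixed
point if $\beta\in B(x)$, and none otherwise. This fiber has an ample
$T$--linearized line bundle, and hence is a single point or empty. The
locus in $X$ of fibers of positive dimension is closed, invariant and
without fixed points; so $\ev$ is finite. Every component of $\cM$ has
dimension at least $n-2$, and $E_\beta\ne X$ as lines are not free.
Thus, $E_\beta$ has pure codimension one.

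(2) and (3). If $C_{x,\gamma}$ is not contained in $E_\beta$, then
$[E_\beta](x)=k\,w_{x,\gamma}$, where $k>0$ is their intersection
multiplicity at $x$. This occurs for at most one $\gamma$, and it does
occur if $\beta\notin B(x^\gamma)$. Therefore,
$$
\sum_{\gamma\in B(x)}\#\big(B(x^\gamma)\setminus B(x)\big)=
\sum_{\gamma\in B(x)}\#\big(B(x)\setminus B(x^\gamma)\big)\le n.
$$
By (b), the classes counted on the left span the quotient of $N_{\mQ}$ by
the span of $B(x)$, and this quotient has dimension $n$. So equality
holds, which gives (2); and these classes form a basis of the quotient,
which gives (3).
\end{proof}

\begin{lemma}\label{involution}
The map $\sigma_x$ is an involution of $B(x)$, and $E_\beta\cdot\beta<0$
for all $\beta\in B(x)$.
\end{lemma}

\begin{proof}
Note that $\sigma_x(\beta)\ne\beta$. Put $y=x^\beta$, and let
$\gamma\in B(x)$ be distinct from $\beta$ and $\sigma_x(\beta)$. We claim
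that $\gamma\in B(y)$ and $w_{y,\gamma}=w_{x,\gamma}$.

Since $C_{x,\gamma}\subseteq E_\beta$, some invariant curve in $\cU$ maps
onto $C_{x,\gamma}$, say with degree $k$. Pull back the family $\cU$ to
the normalization of that curve. This yields a ruled surface
$\Sigma\rightarrow\mP^1$ with an invariant section $C_0$, and an
equivariant map $g:\Sigma\rightarrow X$ such that $g_*C_0=k\gamma$. One
invariant fiber $F$ maps isomorphically to $C_{x,\beta}$. The tangent
weights at $C_0\cap F$ are $w_{x,\gamma}/k$ and $w_{x,\beta}$, so that
$T$ has a dense orbit in $\Sigma$. Let $C_1$ be the other invariant
section. Then $g_*C_1=k\gamma+c\beta$ for some integer $c$. So $g(C_1)$
is an edge through $y$, whose class lies in the span of $\beta,\gamma$
and differs from $\beta$. By (a) and Lemma \ref{exit} (3), this class is
$\gamma$. Hence $c=0$, and $g$ has degree $k$ on $C_1$. Since $C_0$ and
$C_1$ have the same tangent weight at their points in $F$, the claim
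follows.

By the claim, $\sigma_x(\beta)\ne\gamma$ implies
$\sigma_x(\gamma)\ne\beta$. So $\sigma_x$ is an involution.

Put $w=w_{x,\beta}$ and $w'=w_{x,\sigma_x(\beta)}$. By the claim again,
$B(y)\setminus B(x)$ consists of one class $\beta'$. We have
$\sigma_y(\beta')=\beta$, and hence $\sigma_y(\beta)=\beta'$. By
\eqref{edge}, the sum of the tangent weights at $x$ exceeds that at $y$ by
$w$. Since $w_{y,\beta}=-w$, the claim yields $w_{y,\beta'}=w+w'$. Thus,
$[E_\beta](x)=jw'$ and $[E_\beta](y)=j'(w+w')$, where $j,j'>0$. Applying
\eqref{edge} once more gives $j=j'$ and $E_\beta\cdot\beta=-j$.
\end{proof}

\begin{theorem}\label{equality}
Let $X$ be a smooth complex Fano variety of dimension $n\ge 1$, on which a
torus acts with finitely many fixed points and invariant curves. Then
$\rho=2n$ if and only if $n$ is even and $X$ is a product of $n/2$ copies
of the del Pezzo surface of degree $6$.
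\end{theorem}

\begin{proof}
Such a product has Picard number $2n$. Conversely, assume that $\rho=2n$.
By \cite[Theorem 1]{Ca06}, it suffices to show that $X$ is toric.

We first show that the class $\beta$ of any edge spans an extremal ray.
The cone of effective one--cycles is generated by the edges, and
$E_\beta\cdot\beta<0$. So $E_\beta\cdot\alpha<0$ for some edge class
$\alpha$ spanning an extremal ray. Then $E_\alpha\subseteq E_\beta$. At a
fixed point $x\in E_\alpha$, this gives
$\sigma_x(\alpha)=\sigma_x(\beta)$, whence $\alpha=\beta$ by Lemma
\ref{involution}.

The contraction of this ray is equivariant, and birational since
$E_\beta\cdot\beta<0$. Its fibers have dimension at most one. Otherwise,
some invariant fiber would have dimension at least two, and so would
contain two edges through a fixed point \cite[\S2]{Car94}; their classes
would be proportional, contrary to (a). By \cite[Theorem 1.2]{Wi91}, the
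contraction is the blow--up of a smooth variety along a smooth subvariety
of codimension two. Its non--trivial fibers are the lines of class
$\beta$. Thus, $E_\beta$ is smooth and irreducible.

Let $D$ be the union of all $E_\beta$. As $\sigma_x$ is bijective, the
tangent spaces of the components of $D$ through a fixed point $x$ are the
$n$ coordinate hyperplanes of $T_xX$. So $D$ has simple normal crossings
at all fixed points, and hence everywhere. Each edge $C$, with fixed
points $x$ and $y$, lies in exactly $n-1$ components of $D$, and meets
the rest of $D$ transversally at $x$ and $y$ only. For the logarithmic
tangent bundle $\cE=T_X(-\log D)$, we obtain an exact sequence
$$
0\rightarrow\cO_C^{\,n-1}\rightarrow\cE\vert_C\rightarrow
T_C(-x-y)\rightarrow0.
$$
So $\cE$ is trivial on every edge. It follows that $c_1(\cE)=0$, and that
the tautological line bundle on $\mP(\cE)$ has non--negative degree on
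all invariant curves, and hence on all curves. Thus, $\cE$ is numerically
flat. Since $X$ is simply connected and $H^1(X,\cO_X)=0$, the bundle $\cE$
is trivial \cite[Theorem 1.18]{DPS94}.

The connected automorphism group $G$ of the pair $(X,D)$ is linear, with
Lie algebra $H^0(X,\cE)$ of dimension $n$. It fixes any $x\in X^T$ and
acts on $T_xX$ by diagonal matrices. The differential of the resulting
homomorphism $G\rightarrow\mG_m^n$ is, up to sign, the evaluation map from
$H^0(X,\cE)$ to the fiber of $\cE$ at $x$, which is bijective. Hence $G$
is a torus of dimension $n$, and $X$ is toric.
\end{proof}

\end{document}
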